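\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\VV}{{\mathbb{V}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\op}{\operatorname}
\newcommand{\Pic}{\op{Pic}}
\newcommand{\DR}{\op{DR}}
\newcommand{\im}{\op{Im}}
\newcommand{\oM}{{\overline{\calM}}}
\newcommand{\ud}{{\underline{d}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{The Kodaira dimension of the double ramification locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every genus $g\ge 2$ all but finitely many primitive double ramification loci are of general type. For a fixed number of marked points and large weights, we also prove that they satisfy the strong Green--Griffiths--Lang conjecture, with an exceptional set that does not depend on the weights.

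Both results follow from a theorem on arbitrary subvarieties of $M_{g,n}$. If a subvariety is not of general type, then either its Jacobians have a factor of bounded degree, or the linear equivalences among its marked points are generated by those with bounded coefficients. The proof uses pullbacks of the theta divisor to show that the degenerate fibers contribute little to the canonical class.
\end{abstract}

\maketitle

\section{Introduction}

Let $\calM_{g,n}$ be the moduli stack of smooth complex curves of genus $g\ge2$ with $n\ge 2$ labeled points, let $\oM_{g,n}$ be its compactification by stable curves, and let $M_{g,n}\subset\overline M_{g,n}$ be the coarse spaces. Write $\ZZ^n_0$ for the lattice of integer vectors $\ud=(d_1,\ldots,d_n)$ with $\sum d_i=0$, and put $|\ud|:=\sum|d_i|$. Such a vector defines a section $s_\ud=\sum d_ip_i$ of the universal Jacobian. For $\ud\neq0$ the zero locus of $s_\ud$ is the {\it double ramification locus} $\DR_g(\ud)\subset M_{g,n}$, which has pure codimension $g$. We call an irreducible component of it {\it primitive} if it is not contained in $\DR_g(\ud/k)$ for any common divisor $k\ge2$ of the $d_i$.

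In this paper we determine the Kodaira dimension of almost all of these loci in each genus.

\begin{thm}\label{thm:gentype}
Fix $g\ge2$. For all but finitely many vectors $\ud$ of sum zero, of any length and with non-zero entries, every primitive component of $\DR_g(\ud)$ is of general type.
\end{thm}

The strong Green--Griffiths--Lang conjecture predicts that a variety of general type has a proper closed subset containing all of its entire curves and all of its subvarieties that are not of general type. We prove this for large weights, uniformly in $\ud$.

\begin{thm}\label{thm:ggl}
Fix $g,n\ge 2$. There are a number $N$ and a Zariski closed subset $W\subsetneq M_{g,n}$ with the following property. If $\ud\in\ZZ^n_0$ has non-zero entries, $|\ud|>N$, and $Y$ is a primitive component of $\DR_g(\ud)$, then
\begin{enumerate}
\item $Y$ is not contained in $W$;
\item every irreducible subvariety of $Y$ of positive dimension that is not contained in $W$ is of general type;
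\item every non-constant holomorphic map $\CC\to\overline Y\subset\overline M_{g,n}$ has its image in the union of $W$ and the boundary.
\end{enumerate}
\end{thm}

Our main result, from which both statements follow, is Theorem~\ref{thm:main}. It concerns arbitrary subvarieties of $M_{g,n}$, and so applies equally to intersections of several double ramification loci, whether or not they have the expected dimension.

The motivation comes from genus one, where the primitive part of $\DR_1(k,-k)$ is the modular curve $Y_1(k)$. Its degree is the simplest instance of Eliashberg's question on the class of the double ramification cycle. That question was answered over the curves of compact type by Hain \cite{hain} and by Grushevsky and Zakharov \cite{gz}, in terms of the pullback $s_\ud^*T$ of the theta divisor, and over $\oM_{g,n}$ by Janda, Pandharipande, Pixton, and Zvonkine \cite{jppz}. The class does not determine the birational geometry of the locus. Our theorems are the analogue in higher genus of the fact that only finitely many of the curves $Y_1(k)$ are rational or elliptic. Primitivity is needed, since every $\DR_g(2k,-2k)$ has as a component the unirational locus of hyperelliptic curves with two marked Weierstrass points.

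\smallskip
General type is known for $M_{g,n}$ with $n$ large \cite{chm}, \cite{logan}, for certain Hurwitz spaces \cite{fm}, and for many strata of abelian differentials \cite{ccm}. For $g=n=2$ a primitive locus dominates a Siegel threefold of large index, and Theorem~\ref{thm:gentype} then follows from a theorem of Borisov \cite{borisov}. Hyperbolicity results like Theorem~\ref{thm:ggl} are known for covers with high level structure, see \cite{brunebarbe2}, where they come from the high ramification along every boundary divisor. The double ramification loci have no such ramification.

We replace it by the observation that sections of small height cannot be evenly distributed in a degenerate fiber. This idea is due to Hindry and Silverman \cite{hs} for elliptic curves, and was used in higher dimension by David \cite{david}. Looper and Yap \cite{ly} recently developed it into a proof of the torsion and Lang--Silverman conjectures over function fields of curves, and our determinant of theta functions is a form of their transfinite diameter argument. We use the determinant to produce an effective divisor on a base of any dimension, and then pass to the canonical class by the methods of Viehweg and Zuo \cite{vz} and Campana and P\u aun \cite{cp}. In particular, we never need to describe the boundary or the singularities of the closure of $\DR_g(\ud)$. The constants obtained in this way depend on $g$ and are very large, and we do not determine the finitely many exceptions in Theorem~\ref{thm:gentype}.

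\smallskip
In Section~2 we introduce the divisor classes that we need, and construct differentials with poles only along the divisor $D$ where the Jacobian has bad reduction. This part uses standard methods, and its outcome is Proposition~\ref{prop:differentials}. In Section~3 we estimate the vanishing of the determinant, and show in Proposition~\ref{prop:small} that a long relation among the marked points forces the class of $D$ to be small. The theorems are then deduced. For general facts on the moduli of curves we refer to \cite{acg}.

\section{Divisor classes, theta pullbacks, and differentials}

In this section $Z\subset M_{g,n}$ is an irreducible closed subvariety of positive dimension whose general point has no automorphisms. We fix a {\it model} of $Z$. This is a smooth projective variety $X$ with a morphism to $\overline M_{g,n}$, and an open set $U\subset X$ with simple normal crossing complement that maps isomorphically onto an open subset of $Z$ consisting of points without automorphisms. Thus $U$ carries a family of smooth pointed curves, and we write $J(U)$ for the group of sections of its Jacobian.

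For real divisor classes on $X$ we write $A\le A'$ if $A'-A$ is pseudoeffective. Let $\mathcal B$ be the cone of linear functionals on $N^1(X)_\RR$ that are non-negative on pseudoeffective classes. Then $A\le A'$ if and only if $\beta(A)\le\beta(A')$ for all $\beta\in\mathcal B$. The letter $c$ denotes positive constants that depend only on $g$ and $n$, and may change from line to line.

We use the following classes in $\Pic_\QQ(X)$.
\begin{itemize}
\item The pullbacks $\lambda$ and $\delta$ of the Hodge class and of the total boundary class of $\oM_g$. The class $\lambda$ is nef. Since $12\lambda-\delta$ is ample on $\oM_g$, we have $\delta\le12\lambda$. For a component $E$ of $X\setminus U$, let $\delta_E\in\QQ_{\ge0}$ be its multiplicity in $\delta$.
\item The pullbacks $K_i$ of the class $K$ of the relative dualizing sheaf of $\oM_{g,1}\to\oM_g$, under the maps that remember only $p_i$. They are nef.
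\item The class $H:=\lambda+\sum K_i$. For $a\gg0$ the class $a(12\lambda-\delta)+\sum K_i$ is ample on the $n$-th fiber power of the universal stable curve, and so $H$ is big.
\item The sum $D$ of those components of $X\setminus U$ around which the monodromy on $H^1(C,\ZZ)$ is non-trivial.
\item The sum $\Delta$ of those components $E$ for which $\delta_E>0$.
\end{itemize}

We recall how the family behaves near a component $E$ of $X\setminus U$. Restrict it to a general disc transverse to $E$, with coordinate $q$. It acquires stable reduction after a base change $q=u^e$, where $e$ is at most a constant $e_0=e_0(g)$, and one can take $e=1$ if $E\not\subset D$. If the nodes $\nu$ of the central fiber have thicknesses $\ell_\nu$, then $\sum\ell_\nu=e\delta_E$. In particular
\begin{equation}\label{eq:Delta}
\Delta\le e_0\delta\le12e_0\lambda .
\end{equation}
In a suitable symplectic basis the period matrix is
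\begin{equation}\label{eq:period}
\tau(u)=\frac{\log u}{2\pi i}\,Q+(\text{holomorphic}).
\end{equation}
Here, writing $Q[k]=k^tQk$, we have $Q[k]=\sum_\nu\ell_\nu k(\nu)^2$, where $k(\nu)$ is the coefficient of the edge $\nu$ in the cycle of the dual graph determined by $k$. Using the basis of cycles given by a spanning tree, we see two things when $Q\ne0$. First, we may assume that $Q[k]\ge k_1^2$ for all $k\in\RR^g$. Second, the group of components of the N\'eron model, whose order is the determinant of the non-degenerate part of $Q$, has order at most $(e\delta_E)^g$.

\smallskip
Let $T$ be the class of the universal symmetric theta divisor, trivialized along the zero section. It has a canonical metric of semipositive curvature. In the usual coordinates $(\tau,z)$, the norm of a section of $mT$ is its absolute value multiplied by
\begin{equation}\label{eq:metric}
\exp\left(-\pi m(\im\tau)^{-1}[\im z]\right).
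\end{equation}
For $x\in J(U)$ we denote by $T(x)\in\Pic_\QQ(X)$ the Lear extension of $x^*T$, see \cite{hain}. This is the unique extension on which the metric is bounded above and below near the general point of each component of $X\setminus U$.

\begin{prop}\label{prop:theta}
For every $\beta\in\mathcal B$ the function $x\mapsto\beta(T(x))$ is a positive semidefinite quadratic form on $J(U)$, and
$$
\beta(T(s_\ud))\le c\,|\ud|^2\beta(H)\qquad\text{for all }\ud\in\ZZ^n_0 .
$$
\end{prop}
\begin{proof}
The isomorphism in the theorem of the cube is an isometry for the canonical metric, so $T(x)$ is quadratic in $x$. The local weights of the metric on $T(x)$ are plurisubharmonic on $U$ and are bounded near the general point of each boundary divisor. They therefore extend to plurisubharmonic functions, and $T(x)$ is pseudoeffective.

The same construction applies to the section $(2g-2)p-K_C$ over $\calM_{g,1}$, and gives a class $\overline T\in\Pic_\QQ(\oM_{g,1})$ with a singular semipositive metric. Put $y_i:=(2g-2)p_i-K_C\in J(U)$. The local weights on the pullback of $\overline T$ to $X$ are bounded above, so this pullback exceeds $T(y_i)$ by an effective divisor. Now $\Pic_\QQ(\oM_{g,1})$ is spanned by $\lambda$, $K$, and the boundary classes, and the pullback of each boundary class to $X$ lies between $0$ and $\delta$. Hence $T(y_i)\le cH$. Since $(2g-2)s_\ud=\sum d_iy_i$, the bound follows from the Cauchy--Schwarz inequality.
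\end{proof}

For a non-zero torsion-free sheaf $\calG$ on $X$, we write $\mu(\calG):=c_1(\calG)/\op{rk}\calG$.

\begin{prop}\label{prop:differentials}
There are non-zero subsheaves $\calG_j\subset\Omega_X^{\otimes k_j}$, for $j=1,\ldots,r$, with $0\le r\le c$ and $1\le k_j\le c$, such that
$$
\sum_{j=1}^r\mu(\calG_j)\ge H-cD .
$$
\end{prop}
\begin{proof}
We first recall the construction of Viehweg and Zuo. Let $\VV$ be the variation of Hodge structure of a family of polarized abelian varieties of dimension $h$ over $U$. Suppose that it extends to $X\setminus D'$, where $D'$ is a union of components of $X\setminus U$, and let $\lambda_\VV\in\Pic_\QQ(X)$ be its Hodge class. If the period map is constant, then $\lambda_\VV=0$. Otherwise, we claim that for some $1\le k\le h$ there is a non-zero subsheaf $\calG\subset\Omega_X^{\otimes k}$ with
\begin{equation}\label{eq:VZ}
\mu(\calG)\ge\lambda_\VV-hD' .
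\end{equation}

Indeed, $\lambda_\VV$ is the top graded piece of the Higgs bundle of $\bigwedge^h\VV$. Let $k$ be maximal such that the $k$-th iterate of the Higgs field is non-zero on it. Then $1\le k\le h$, and this iterate takes values in $\calN\otimes\Omega^{\otimes k}$, where $\calN$ is the kernel of the Higgs field. We obtain a non-zero map $\lambda_\VV\otimes\calN^\vee\to\Omega^{\otimes k}$ over $U$. Let $\calG'\subset\Omega_X(\log D')^{\otimes k}$ be the saturated subsheaf that generically agrees with its image. On a Kawamata cover of $X$ on which the monodromy is unipotent, the map extends to the canonical extensions, and its image lies in the pullback of $\calG'$. On this cover $\calN^\vee$ is weakly positive (see \cite{zuo}, \cite{brunebarbe1}, \cite{pw}), so its torsion-free quotients have pseudoeffective determinants. Thus $\mu(\calG')\ge\lambda_\VV$, and $\calG:=\calG'(-kD')$ satisfies (\ref{eq:VZ}).

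We apply this to two kinds of families. The first is the family of Jacobians. Its variation of Hodge structure extends across the divisors with trivial monodromy, so the right hand side of (\ref{eq:VZ}) is $\lambda-gD$.

The second comes from the construction of Kodaira and Parshin \cite{parshin}. Over a finite \'etale cover of $\calM_{g,1}$ there is a smooth family of covers of $C$ branched exactly over $p$. The Weil restriction of its Jacobian is a family of abelian varieties over $\calM_{g,1}$, of some dimension $h=h(g)$. By the theorems of de Franchis and Torelli, it is not isotrivial on the fibers of $\calM_{g,1}\to\calM_g$. Its Hodge class in $\Pic_\QQ(\oM_{g,1})$ therefore contains $K$ with a coefficient $b=b(g)>0$. Let $\VV_i$ be the pullback of this family to $U$ by means of $p_i$, and let $\lambda_i'$ be its Hodge class. As in the previous proof,
\begin{equation}\label{eq:parshin}
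\lambda'_i\ge bK_i-c\lambda .
\end{equation}
The smooth family of curves and its sections extend over the general point of every boundary divisor not contained in $D\cup\Delta$, so $\VV_i$ extends to $X\setminus(D\cup\Delta)$. By (\ref{eq:Delta}) and (\ref{eq:parshin}), the right hand side of (\ref{eq:VZ}) for $\VV_i$ is at least $bK_i-c\lambda-hD$.

We now take $\lceil1/b\rceil$ copies of the sheaf attached to each $\VV_i$, and enough copies of the sheaf attached to the Jacobians to make the total coefficient of $\lambda$ at least one. Families with constant period map are omitted. This does no harm, because for them the right hand side of (\ref{eq:VZ}) is $\le0$.
\end{proof}

To pass from these sheaves to the canonical class we will use the following result.

\begin{thm}[Campana and P\u aun \cite{cp}]\label{thm:cp}
Let $X$ be a smooth complex projective variety, and let $k\ge1$.
\begin{enumerate}
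\item If $\Omega_X^{\otimes k}$ has a subsheaf with big determinant, then $K_X$ is big.
\item If $K_X$ is pseudoeffective, then so is the determinant of every torsion-free quotient of $\Omega_X^{\otimes k}$.
\end{enumerate}
\end{thm}

\section{The canonical class of the double ramification locus}

In this section we bound the class of $D$ by pullbacks of the theta divisor, and then prove the theorems. We keep the notation of Section~2.

\begin{prop}\label{prop:det}
There is a constant $0<\gamma\le1$, depending only on $g$, with the following property. Let $m$ and $B$ be positive integers with $12\mid m$, and put $R:=m^g$ and $M:=((e_0B)^g)!$. Let $x_1,\ldots,x_R\in M\cdot J(U)$, and suppose that on some fiber no non-zero section of $mT$ vanishes at all the $x_j$. Then
$$
\gamma D\le\frac1R\sum_{j=1}^RT(x_j)+\left(\frac1m+\frac{12}B\right)\lambda .
$$
\end{prop}
\begin{proof}
The $R$ theta functions
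$$
\theta_a(\tau,z):=\sum_{k\in a+\ZZ^g}\exp\left(\pi im\,\tau[k]+2\pi im\,k^tz\right),\qquad a\in\tfrac1m\ZZ^g/\ZZ^g,
$$
form a basis of the sections of $mT$ on each fiber. Since $m$ is even, the vector $(\theta_a)$ is a Jacobi form of weight $1/2$ for a representation of the metaplectic group with finite image. Let $z_j$ be a local logarithm of $x_j$. Then
$$
F:=\det\left(\theta_a(\tau,z_j)\right)_{a,j}
$$
is, up to roots of unity, a section over $U$ of the $\QQ$-line bundle
$$
L:=\frac R2\lambda+m\sum_jT(x_j),
$$
and $F\ne0$ by assumption. We estimate its order along a component $E$ of $X\setminus U$, working on the disc of (\ref{eq:period}). On this disc $dz_1\wedge\cdots\wedge dz_g$ generates $\lambda$, and the eigenvalues of $\im\tau$ are bounded away from zero.

The product of $|\theta_a(\tau,z)|$ and the factor (\ref{eq:metric}) is at most
$$
\sum_{k\in a+\ZZ^g}\exp\left(-\pi m(\im\tau)\left[k+(\im\tau)^{-1}\im z\right]\right),
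$$
which is bounded uniformly in $z$ and $u$. Hence $F$ has no pole along any $E$. For $E\subset D$ we distinguish three cases.

\smallskip
{\it Suppose that $Q\ne0$ and $\delta_E\le B$.} Then $M$ annihilates the group of components of the N\'eron model. So each $x_j$ specializes to the identity component, and we may take $z_j(u)$ to be holomorphic at $u=0$. For at least half of the characteristics $a$ the distance from $a_1$ to $\ZZ$ is at least $1/4$. For these we have $Q[k]\ge k_1^2\ge1/16$ on $a+\ZZ^g$, and therefore
$$
\theta_a(\tau(u),z_j(u))=O\left(|u|^{m/32}\right)\qquad\text{for all }j.
$$
The remaining rows of the determinant are bounded, so $F$ vanishes to order at least $Rm/64$ in $u$.

\smallskip
{\it Suppose that $Q=0$.} Then the Jacobians extend over the $u$-disc, with central fiber a principally polarized abelian variety $A$. Since $E\subset D$, the deck transformation of the disc induces an automorphism $\varphi\ne1$ of $A$ preserving the polarization. The $x_j$ are defined over the $q$-disc, so the points $x_j(0)$ are fixed by $\varphi$.

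Choose a translate of the theta divisor that passes through the origin and does not contain the image of $\varphi-1$. Its preimage $G$ under $\varphi-1$ is a divisor containing all the fixed points of $\varphi$. We have $(\varphi-1)^*T+(\varphi+1)^*T\equiv4T$, so $6T-G$ is ample, and hence effective. Thus there is a non-zero section $\sigma$ of $6T$ on $A$ that vanishes at all the fixed points. Extend it to the family over the disc, so that $\sigma(x_j(u))=O(u)$.

The products of $\sigma^{m/12}$ with the theta functions of level $m/2$ are $R/2^g$ sections of $mT$, and they are linearly independent on $A$. They can therefore be completed to a basis that differs from $(\theta_a)$ by a holomorphic matrix invertible at $u=0$. Computing the determinant in this basis, we find that $F$ vanishes to order at least $Rm/(12\cdot2^g)$ in $u$.

\smallskip
{\it The remaining components have $\delta_E>B$.} Their sum $D''$ satisfies $D''\le\delta/B\le12\lambda/B$.

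\smallskip
Put $\gamma:=1/(64\cdot2^ge_0)$. The first two cases show that $L-\gamma Rm(D-D'')$ is effective. Dividing by $Rm$ and adding the bound for $D''$ gives the result.
\end{proof}

To ensure that the determinant is non-zero, we use the simplest case of the zero estimates of Masser, W\"ustholz, and Philippon \cite{philippon}, whose proof we recall. Degrees of subvarieties are taken with respect to the principal polarization, and $\Sigma(j)$ denotes the set of sums of $j$ elements of a set $\Sigma$.

\begin{lem}\label{lem:zero}
Let $A$ be a principally polarized abelian variety of dimension $g$, and let $\Sigma\subset A$ be a finite set containing $0$. If an effective divisor $G\equiv mT$ contains $\Sigma(g)$, then there is an abelian subvariety $A'\ne A$ such that
$$
\#\left((\Sigma+A')/A'\right)\cdot\deg A'\le g!\,m^g .
$$
\end{lem}
\begin{proof}
The sets $G_j:=\{y\mid y+\Sigma(j)\subset G\}$, for $0\le j\le g$, are non-empty and decreasing, and have dimension less than $g$. So $\dim G_j=\dim G_{j+1}$ for some $j$. Let $V$ be a component of $G_{j+1}$ of maximal dimension, let $A'$ be the identity component of its stabilizer, and put $S:=\{y\mid V+y\subset G_j\}$. Then $\Sigma\subset S$. Each translate $V+y$ with $y\in S$ is a component of $G_j$, so $S$ is a finite union of cosets of $A'$. On the other hand, $S$ is an intersection of translates of $G$, and by B\'ezout's inequality the degrees of its components add up to at most $G^g=g!\,m^g$.
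\end{proof}

For any irreducible subvariety $Z\subset M_{g,n}$ we define its {\it lattice of relations}
$$
\Lambda(Z):=\{\ud\in\ZZ^n_0\mid s_\ud\text{ vanishes identically on }Z\}.
$$
We consider the following two conditions, which depend on a number $N$.
\begin{itemize}
\item[$(a_N)$] The lattice $\Lambda(Z)$ is not generated by its elements with $|\ud|\le N$.
\item[$(b_N)$] The Jacobian at a very general point of $Z$ has no non-zero proper abelian subvariety of degree at most $N$.
\end{itemize}

\begin{prop}\label{prop:small}
For every $\varepsilon>0$ there is an $N=N(g,n,\varepsilon)$ such that $(a_N)$ and $(b_N)$ imply $D\le\varepsilon H$.
\end{prop}
\begin{proof}
Choose $m$ and $B$ as in Proposition~\ref{prop:det} with $1/m+12/B\le\gamma\varepsilon/2$. This fixes $M$. Write $\Lambda=\Lambda(Z)$, and identify $\Gamma:=\ZZ^n_0/\Lambda$ with a subgroup of $J(U)$. Let $\beta\in\mathcal B$. By Proposition~\ref{prop:theta}, the function $P(\ud):=\beta(T(s_\ud))$ extends to a positive semidefinite quadratic form on $\ZZ^n_0\otimes\RR$, with $P(v)\le c|v|^2\beta(H)$. It vanishes on $\Lambda$, so $\Lambda$ lies in its kernel.

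By $(a_N)$ there is a vector $w\in\Lambda$ that is not a sum of elements of $\Lambda$ of norm at most $N$. Let $\mathbf e_i$ be the standard basis vectors. Join $0$ to $w$ by a path in $\ZZ^n_0$ with steps $\pm(\mathbf e_i-\mathbf e_n)$, in such a way that each vertex has the form $v=tw+\rho(v)$ with $t\in\RR$ and $|\rho(v)|\le2n$.

We claim that the vertices of this path lie in more than $N/2$ classes modulo $\Lambda$. Suppose not. If the path has more than $N/2$ steps, then two of its first $\lfloor N/2\rfloor+1$ vertices are congruent, and their difference is an element of $\Lambda$ of norm at most $N$. Deleting the steps between them gives a shorter path whose vertices lie in the same classes. Repeating this, we write $w$ as a sum of elements of $\Lambda$ of norm at most $N$, a contradiction.

Cover the ball $|\rho|\le2n$ by $I=I(n,\eta)$ sets of diameter at most $\eta$. One of them contains $\rho(v)$ for more than $N/(2I)$ pairwise incongruent vertices $v$. Let $v_0$ be one of these vertices, and let $\Sigma\subset M\Gamma$ be the set of classes of the vectors $M(v-v_0)$. Multiplication by $M$ on $\Gamma$ has kernel of order at most $M^n$, so
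$$
\#\Sigma\ge\frac{N}{2IM^n}.
$$
Since $w$ lies in the kernel of $P$, we have $P(M(v-v_0))=M^2P(\rho(v)-\rho(v_0))$. It follows that $P\le cg^2M^2\eta^2\beta(H)$ on $\Sigma(g)$. We choose $\eta$ so that $cg^2M^2\eta^2\le\gamma\varepsilon/2$, and then we choose $N>2IM^ng!\,m^g$. These choices depend only on $g$, $n$, and $\varepsilon$.

The group $\Gamma$ injects into the Jacobian at a very general point of $U$. By Lemma~\ref{lem:zero}, no non-zero section of $mT$ on this Jacobian vanishes on $\Sigma(g)$: the case $A'=0$ is excluded by the size of $\Sigma$, and the case $A'\ne0$ by $(b_N)$. We can therefore select $x_1,\ldots,x_R\in\Sigma(g)$ to which Proposition~\ref{prop:det} applies, and we get
$$
\gamma\beta(D)\le\frac{\gamma\varepsilon}2\beta(H)+\frac{\gamma\varepsilon}2\beta(\lambda)\le\gamma\varepsilon\beta(H).
$$
This holds for every $\beta\in\mathcal B$, so $D\le\varepsilon H$.
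\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Fix $g,n\ge2$. There are constants $N$ and $c$ such that every irreducible closed subvariety $Z\subset M_{g,n}$ of positive dimension satisfying $(a_N)$ and $(b_N)$ is of general type. Moreover, the general point of $Z$ has no automorphisms, on any model $X$ of $Z$ we have
\begin{equation}\label{eq:main}
\lambda+\sum_{i=1}^nK_i\le c\,K_X,
\end{equation}
and no holomorphic map $\CC\to X$ has Zariski dense image.
\end{thm}
\begin{proof}
Suppose first that the general point of $Z$ has an automorphism $\varphi$ of order $k>1$. Then $k\le4g+2$. If $C/\langle\varphi\rangle$ has positive genus, its Jacobian gives a non-zero proper abelian subvariety of the Jacobian of $C$. The degree of this subvariety depends only on the topological type of the action, and so is bounded. If $C/\langle\varphi\rangle$ is rational, then $k(p_i-p_j)\sim0$ for all $i$ and $j$. In this case $\Lambda(Z)$ contains $k\ZZ^n_0$, and so is generated by vectors of bounded norm. Both cases are excluded for large $N$, and we may choose a model $X$.

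By Propositions~\ref{prop:differentials} and~\ref{prop:small}, for large $N$ we have
$$
\sum_j\mu(\calG_j)\ge H/2 .
$$
Since $H$ is big, the sum is not empty, and the image of $\bigotimes\calG_j$ in $\Omega_X^{\otimes\sum k_j}$ has big determinant. By Theorem~\ref{thm:cp}(1), the variety $X$ is of general type. By Theorem~\ref{thm:cp}(2), we then have $c_1(\calG_j)\le c_1(\Omega_X^{\otimes k_j})$. As $k_j$ and $\dim X$ are bounded, this gives $\mu(\calG_j)\le cK_X$. Summing over $j$ proves (\ref{eq:main}).

For the last statement we use the following inequality of Brotbek and Brunebarbe \cite{bb}. Let $\VV$ be a polarized variation of Hodge structure of weight one on $X\setminus D'$, and let $f:\CC\to X$ be a non-constant holomorphic map whose image is not contained in $D'$. Let $\mathsf T(r,\cdot)$ be the Nevanlinna characteristic of $f$, and let $\mathsf N^{[1]}(r,D')$ be its truncated counting function. Then for an ample class $A$, and for $r$ outside a set of finite measure,
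$$
\mathsf T(r,\lambda_\VV)\le c_\VV\,\mathsf N^{[1]}(r,D')+O\left(\log r+\log\mathsf T(r,A)\right),
$$
where $c_\VV$ depends only on the rank of $\VV$.

Suppose that $f$ has dense image. Then $\mathsf N^{[1]}(r,D')\le\mathsf T(r,D')+O(1)$, and every inequality between divisor classes gives the same inequality between their characteristics, up to $o(\mathsf T(r,A))$. We apply the inequality above to the Jacobians and to the $\VV_i$. Together with (\ref{eq:Delta}) and (\ref{eq:parshin}), it gives
$$
\mathsf T(r,H)\le c\,\mathsf T(r,D)+o(\mathsf T(r,A))+O(\log r).
$$
For large $N$ we have $cD\le H/2$ by Proposition~\ref{prop:small}. Since $H$ is big, it follows that $\mathsf T(r,A)=O(\log r)$. Thus $f$ extends to $\PP^1$, and $X$ is a rational curve, which is impossible since $X$ is of general type.
\end{proof}

Condition $(b_N)$ cannot be dropped when $g\ge3$. Take the double covers of a fixed elliptic curve that are branched at two fixed points whose difference has large finite order, and at $2g-4$ further points moving in a pencil. Marking the first two ramification points gives a rational curve in $M_{g,2}$ on which $p_1-p_2$ has large finite order.

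It remains to check the two conditions for the double ramification loci. Let $f$ be a function on $C$ with divisor $\sum d_ip_i\ne0$. The zero locus of $s_\ud$ in $\calM_{g,n}$ is smooth, and its conormal space is
\begin{equation}\label{eq:conormal}
\frac{df}f\cdot H^0(K_C)\subset H^0\Big(2K_C+\sum p_i\Big),
\end{equation}
see for example \cite{schmitt}.

\begin{prop}\label{prop:generic}
If $\ud$ has non-zero entries and $Y$ is a primitive component of $\DR_g(\ud)$, then $\Lambda(Y)=\ZZ\ud$, and the Jacobian at a very general point of $Y$ is simple.
\end{prop}
\begin{proof}
Let $\ud'\in\Lambda(Y)$ be non-zero, with corresponding function $f'$. By (\ref{eq:conormal}), multiplication by the ratio of $df'/f'$ and $df/f$ preserves $H^0(K_C)$. It has an eigenvector there, so the ratio is constant. Comparing residues shows that $\ud'$ is proportional to $\ud$, and primitivity gives $\Lambda(Y)=\ZZ\ud$.

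Suppose that the Jacobian at a very general point is not simple. Then its isogeny decomposition persists on an analytic neighborhood in $Y$, and gives a splitting $H^0(K_C)=V_1\oplus V_2$ with $V_1,V_2\ne0$. The codifferential of the period map is multiplication of differentials, so the span $V_1V_2$ of the products is conormal to $Y$. It consists of holomorphic quadratic differentials, and so by (\ref{eq:conormal}) it lies in $(df/f)\cdot H^0(K_C-\sum p_i)$. Hence
$$
h^0\Big(K_C-\sum p_i\Big)\ge\dim V_1V_2\ge\dim V_1+\dim V_2-1=g-1 .
$$
Therefore $C$ is hyperelliptic, $n=2$, and $p_2$ is the conjugate of $p_1$. On a fixed curve, the difference of a point and its conjugate is not constant. So $Y$, which has dimension $2g-1$, dominates the hyperelliptic locus. But the Jacobian of a very general hyperelliptic curve is simple \cite{mori}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ggl}]
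Take $N$ from Theorem~\ref{thm:main}. Let $W$ be the union of the loci $\DR_g(\ud')$ with $0<|\ud'|\le N$, and of the locus of curves whose Jacobian has a non-zero proper abelian subvariety of degree at most $N$. This is a proper closed subset of $M_{g,n}$, and it does not contain $Y$ by Proposition~\ref{prop:generic}.

Let $Z\subset Y$ be irreducible and not contained in $W$. Then $Z$ satisfies $(b_N)$. The lattice $\Lambda(Z)$ contains $\ud$ and has no non-zero element of norm at most $N$, so $Z$ also satisfies $(a_N)$. Theorem~\ref{thm:main} now gives (2). It also gives (3), because an entire curve lifts to any model of its Zariski closure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gentype}]
By Theorem~\ref{thm:ggl} there are finitely many exceptions for each $n$, so it suffices to show that there are none for large $n$. Let $Y$ be a component of $\DR_g(\ud)$, with $n\ge2g-1$. At a given point of $Y$, some $g$ of the marked points impose independent conditions on $H^0(K_C)$. By (\ref{eq:conormal}), forgetting these points gives a generically finite dominant map $Y\to M_{g,k}$, where $k=n-g$. It is thus enough to know that $M_{g,k}$ is of general type for large $k$. This goes back to \cite{chm} and \cite{logan}. For completeness we give a short argument, in which the constants $c$ depend only on $g$.

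Let $k\ge 2g+3$, and let $X$ be a model of $M_{g,k}$. Pulling back logarithmic volume forms from the $k$-th fiber power of the universal stable curve, we get
$$
K_X+D+\Delta\ge13\lambda-\delta+\sum K_i\ge\sum K_i .
$$
The class $K$ is big on $\oM_{g,1}$, so $\Delta\le c\lambda\le cK_i$ for each $i$. Over a component of $D$ that is not in $\Delta$, the limit curve is smooth and has a non-trivial automorphism fixing the limits of all the marked points. Such an automorphism has at most $2g+2$ fixed points, so among any $2g+3$ marked points two collide. Since $K_1+K_2$ is big on $\oM_{g,2}$, the divisor on which $p_i$ and $p_j$ collide is at most $c(K_i+K_j)$. Hence $D+\Delta\le c\sum_{i\in S}K_i$ for every set $S$ of $2g+3$ indices. Averaging over $S$ gives
$$
K_X\ge\left(1-\frac ck\right)\sum_{i=1}^kK_i ,
$$
and the right hand side is big once $k>c$.
\end{proof}

\end{document}
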